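\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ther}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\CP{\mathbf{CP}}
\def\HH{\mathcal{H}}
\def\BB{\mathcal{B}}
\def\GG{\mathcal{G}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\def\UU{\mathcal{U}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Seiberg-Witten invariants of homology tori modulo odd primes}
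\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
On a spin $4$-manifold, part of the Seiberg-Witten invariant is determined by cohomology. This rigidity comes from charge conjugation, an involution, and so it takes the form of congruences modulo $2$. Morgan and Szab\'o~\cite{MS} found such a congruence for homotopy K3 surfaces, and Ruberman and Strle~\cite{RS} found one for homology tori. After further work of Bauer~\cite{Bauer} and Li~\cite{Li}, Baraglia~\cite{Baraglia} computed the mod $2$ invariant of every spin structure.

We show here that for homology tori there is a corresponding statement at every prime. As in~\cite{RS}, a \emph{homology torus} is a closed oriented smooth spin $4$-manifold $X$ with $H_1(X;\Z)\cong\Z^4$ and $H_2(X;\Z)\cong\Z^6$. Its \emph{determinant} is $\det(X)=|\langle\alpha_1\alpha_2\alpha_3\alpha_4,[X]\rangle|$, for any basis $\{\alpha_j\}$ of $H^1(X;\Z)$. Let $\m(X)$ be the sum of the Seiberg-Witten invariants of all $\mathrm{Spin}^c$ structures with zero-dimensional moduli space. Conjugation pairs off all terms but one, so the theorem of Ruberman and Strle says that $\m(X)\equiv\det(X)\pmod 2$.

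\begin{ther}\label{main}
Let $X$ be a homology torus with $\det(X)\neq0$. Then a prime divides $\m(X)$ if and only if it divides $\det(X)$. In particular $\m(X)\neq 0$, and $\m(X)=\pm1$ if and only if $X$ has the integral cohomology ring of $T^4$.
\end{ther}

The closest earlier result is due to Lin and Miller Eismeier~\cite{LME}, who computed $\m(X)$ when $X$ contains a non-separating $3$-torus. Theorem~\ref{main} needs no such submanifold and no hypothesis on the fundamental group. The examples in section 7 show that $\det(X)$ does not determine the exponents of the primes in $\m(X)$. We expect that $\m(X)=0$ when $\det(X)=0$, but we do not prove this.

The symmetry of order $p$ that replaces conjugation acts on flat $\PU(p)$ connections, so we first express $\m(X)$ in terms of these. Let $c\in H^2(X;\Z)$ be primitive with $c^2=0$, and let $E$ be the bundle of rank $N$ with $c_1=c$ and $c_2=0$. Denote by $q(N,c)$ the signed count of projectively flat connections on $E$ with fixed determinant, modulo gauge transformations of determinant one. This is the degree zero instanton invariant of~\cite{Kronheimer}.

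\begin{ther}\label{flat}
If $\det(X)\ne0$, the basic classes of $X$ lie in an isotropic summand $P\subset H^2(X;\Z)$ of rank $3$. For every primitive $c\in P$ and every $N\geq2$,
$$q(N,c)=\pm N^2\,\m(X)^{N-1}.$$
\end{ther}

Formulas of this kind were predicted by Mari\~no and Moore~\cite{MM}. Our proof belongs to the non-abelian monopole program of Pidstrigach--Tyurin and Feehan--Leness~\cite{PT,FL}. Zentner~\cite{Zentner} proposed its higher rank version, and gave evidence that only monopoles of rank one should contribute. We avoid gluing theory by letting the determinant connection vary over the Jacobian. This gives a relation, multiplied by $\det(X)$, to which no bubbled solution contributes.

Sections 2 and 3 set up the equations and the relation, and section 4 shows that the basic classes are isotropic. That section is related to the proof of the simple type conjecture by He, Li and Wang~\cite{HLW}, in which reducible solutions with rationally trivial class are also discarded. We give a full argument because we need products of distinct basic classes, and invariants with insertions from $H_1(X)$. Theorem~\ref{flat} is proved in section 5, using flags in the manner of Mochizuki and Joyce~\cite{Mochizuki,Joyce}. Section 6 computes $q(p,c)$ modulo $p^3$, by the method that Ruberman and Saveliev~\cite{RSa} used for $p=2$.

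We now fix conventions. Let $S^\pm$ be the spinor bundles of a spin structure, and let $J=H^1(X;S^1)$. We identify a line bundle with its first Chern class. The intersection form is hyperbolic, so $b^+=3$ and the Dirac operator on $S^+\otimes V$ has index $\ch_2(V)$. The Seiberg-Witten moduli space of $S^+\otimes L$ has dimension $L^2$, and defines a class
$$u_L\in H_{L^2}(J\times\CP^\infty;\Q)$$
in the homology of the irreducible configuration space. We call $L$ \emph{basic} if $u_L\ne0$. The basic classes form a finite set, invariant under $L\mapsto-L$. When $L^2=0$ we write $\SW(L)$ for the integer $u_L$.

Let $\HH$ be the space of self-dual harmonic forms. For $a\in H^2(X;\Q)$, let $a^+\in\HH$ be the self-dual part of the harmonic representative of $2\pi a$. We choose a generic metric, so that $a\mapsto a^+$ is injective, and denote its countable image by $\BB$. The symbol $F_A$ stands for $i$ times the curvature of $A$. Configurations are of class $L^6_1$, hence continuous, and the equations take values in $L^6$.

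A compact moduli space is the zero set of a Fredholm section, so it has a homology class whether or not it is regular. All counts refer to this class. Since $c_2(S^+)=0$, we may fix a unit section of $S^+$. It identifies the symbol of $d^*+d^+$, coupled to a real bundle $V$, with that of the adjoint Dirac operator coupled to $V\otimes\C$. All our deformation operators then have gauge-invariant complex linear symbols, and we orient them accordingly. These orientations are compatible with direct sums. For the Seiberg-Witten equations they amount to one choice of homology orientation.

\section{Monopoles of higher rank}
For a Hermitian bundle $E$, define the quadratic map $\mu$ on $S^+\otimes E$ by the Weitzenb\"ock formula
$$\|D_A\psi\|^2=\|\nabla_A\psi\|^2+\tfrac14\textstyle\int s|\psi|^2+\langle F_A^+,\mu(\psi)\rangle .$$
Up to a constant, $\mu(\psi)$ is the part of $\psi\psi^*$ that is trace-free on $S^+$. We use two systems of equations. In both, $\eta\in\HH$ is one of the \emph{unknowns}, we divide by the full unitary gauge group, and $\sigma_i,\varphi_i$ are perturbation terms.

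In the first system $E_1=E$ has rank $N$, and $\psi_1\in\Gamma(S^+\otimes E)$:
\begin{equation}
D_A\psi_1=\sigma_1,\qquad F_A^+=\mu(\psi_1)+\varphi_1+\eta. \tag{I$_N$}
\end{equation}
In the second, $E$ has rank $2$, there is also a line bundle $M$ with connection $B$, and $\psi_i\in\Gamma(S^+\otimes E_i)$, where $E_1=E$ and $E_2=E\otimes M$:
\begin{equation}
\begin{gathered}
D\psi_i=\sigma_i,\qquad F_A^+=\mu(\psi_1)+\varphi_1+\mu(\psi_2)+\varphi_2+\zeta,\\
F_B^+=\tr(\mu(\psi_2)+\varphi_2)+\eta .
\end{gathered}\tag{II}
\end{equation}
Here $\zeta=(R+\frac14\sqrt{1+\|\eta\|^2})\,\zeta_0$, where $R$ is a large constant and $\zeta_0\in\HH$ is a unit vector with no positive multiple in $\BB$. We abbreviate the curvature equations of either system as $F^+=\mu(\psi)+\varphi+\tau$, where $\tau$ is $\eta$ or $(\zeta,\eta)$.

Having fixed $E$, we say that a solution has \emph{level} $\ell\ge0$ if it lives on the bundle with the same rank and $c_1$ and with $\ch_2=\ch_2(E)+\ell$. The formal dimension at level $0$ is
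\begin{equation}\label{dim}
D=3+2\textstyle\sum_i\ch_2(E_i)-2\ch_2(\End E).
\end{equation}
With each level it drops by $4N-2$ for (I$_N$), and by $4$ for (II).

A sequence of configurations converges \emph{weakly} if $\eta$ converges, the spinors are bounded in $L^4$, and, after bundle isomorphisms off a finite set, the connections and spinors converge weakly in $L^6_{1,\mathrm{loc}}$ off that set. A perturbation is \emph{admissible} if it is gauge equivariant, is uniformly bounded in $C^0$, and converges in measure along weakly convergent sequences. Our perturbations will also be smooth, with compact derivative. The one exception, in section 5, has these last properties on the irreducible configurations.

\begin{proposition}\label{compact}
Consider solutions of all levels to {\rm(I$_N$)}, $N\geq2$, or to {\rm(II)}, with perturbation terms bounded in $C^0$ by a given constant.
\begin{enumerate}
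\item The level, $\eta$ and $\|F\|_{L^2}$ are bounded. If $R$ is large, no solution of {\rm(II)} has $\psi_1=0$ or $\psi_2=0$.
\item A sequence of solutions of level $\ell$ has a subsequence converging weakly to a configuration of level at least $\ell$. For an admissible perturbation the limit is a solution, and the convergence is strong if its level is $\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We need two pointwise facts. The first is that $\mu(\psi)=0$ only for $\psi=0$, so that $|\psi|^2\le C|\mu(\psi)|$. For (I$_N$) this holds because $\psi\psi^*$ has rank at most one. For (II), the equation $\mu(\psi)=0$ gives $\tr\mu(\psi_i)=0$ for both $i$, so each $\psi_i$ is a multiple of an isometry $(S^+)^*\to E_i$. Viewed as maps $\Lambda^+\to\mathfrak{su}(E)$, the $\mu(\psi_i)$ are then non-negative multiples of isometries with the same orientation. In dimension three such maps cannot cancel unless both vanish.

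The second fact is that $\mu(\psi)=-\tau$ forces $\eta=0$ for (I$_N$), and $\zeta=0$ or $\zeta=\eta$ for (II). In a unitary basis of $S^+$, the off-diagonal entry of $\mu(\psi_i)$ is a product $\alpha_i\beta_i$ of a column and a row. For $N\ge2$ this is not a non-zero scalar, which settles (I$_N$). For (II), if $\zeta\neq0$ then for almost every basis its off-diagonal entry $\zeta_\C$ is non-zero. The square matrices with columns $\alpha_i$ and rows $\beta_i$ satisfy $\alpha\beta=-\zeta_\C$, hence also $\beta\alpha=-\zeta_\C$. Thus $\eta_\C=-\beta_2\alpha_2=\zeta_\C$, and so $\eta=\zeta$.

Substitute $\mu(\psi)=F^+-\varphi-\tau$ in the Weitzenb\"ock formula. The term $\langle F^+,\tau\rangle$ depends only on $\tau$ and the first Chern classes, and $\|\psi\|^2\le C(1+\|F^+\|+\|\tau\|)$. Hence
\begin{equation}\label{energy}
\|F^+\|^2\le C(1+\|\tau\|),
\end{equation}
with $C$ independent of $R$. On the other hand, $|F^+-\varphi|$ is at least the distance from $-\tau$ to the closed cone $\operatorname{im}\mu$. For large $\eta$, the direction of $\tau$ stays in a compact set on which this distance is not identically zero on $X$, by the second fact and unique continuation. So $\|\tau\|\le C(1+\|F^+\|)$ for large $\eta$, and \eqref{energy} bounds $\eta$. If one spinor vanishes in (II), the second fact for (I$_2$) gives $\|\zeta\|\le C(1+\|F^+\|)$. Since $\|\tau\|\le C\|\zeta\|$, this contradicts \eqref{energy} for large $R$. The Chern-Weil formula now gives the rest of (1).

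Pairing the Weitzenb\"ock identity with $|\psi|^8\psi$, and absorbing the term in $\nabla\psi$, gives $\int|\psi|^{12}\le C\int(|\psi|^8+|\psi|^{10})$. Thus $F^+$ is bounded in $L^6$. Part (2) follows from Uhlenbeck's compactness and removable singularity theorems, in the form used for non-local perturbations in \cite[\S3]{Kronheimer}, together with elliptic estimates for the Dirac equation.
\end{proof}

We build perturbations from the operator $G=(1+\nabla^*\nabla)^{-1}\colon L^6\to L^6_2$, which depends smoothly on the connection. By the maximum principle, $G$ does not increase sup norms, and it preserves non-negative Hermitian endomorphisms. Suppose that connections converge weakly, and that uniformly bounded sections $v_n$ converge in measure to $v$. Then $Gv_n\to Gv$ in measure. Indeed, $Gv_n$ is bounded in $L^\infty$ and its covariant derivative is bounded in $L^2$. Any limit solves the equation for $Gv$ off a finite set, and therefore on $X$, because points have zero capacity.

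Fix countable dense sets of smooth real functions and of smooth sections of $(S^+)^*$. The \emph{words} of type $i$ are the sections of $E_i$ obtained as follows. We start with the contractions of $\psi_i(1+|\psi_i|^2)^{-1/2}$ with the chosen sections. We then repeatedly apply $G$, multiplication by the chosen functions, and the endomorphisms $w_1w_2^*\in\End E=\End E_i$, where $w_1,w_2$ are words of a common type. Each word is uniformly bounded, and converges in measure along weakly convergent sequences. It is also a smooth map into $L^6_1$, with derivatives bounded on bounded sets.

\begin{lemma}\label{words}
The words of type $i$ span, at every point, a parallel subbundle $E_i'\subset E_i$ which contains $\psi_i$. Their $L^2$ inner products determine $E_i'$, its connection and $\psi_i$ up to isomorphism. If $E_i'=E_i$ for all $i$, then the stabilizer is trivial, and the inner products and $\eta$ determine the configuration up to gauge.
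\end{lemma}

\begin{proof}
A bounded operator between spaces of $L^2$ sections that commutes with functions is a measurable bundle map. If it also commutes with $G$, then it commutes with $[\nabla^*\nabla,f]=\Delta f-2\nabla_{\operatorname{grad}f}$, so it is parallel. Applied to the projection onto the closed span of the words, this shows that the span is $L^2(E_i')$ for a parallel subbundle $E_i'$. The words span every fibre because $G^2\colon L^2\to C^0$ is continuous with dense image.

If two configurations have the same inner products, we apply the same observation to the isometry that matches their words. For (II) with $E_i'=E_i$, the two isometries induce the same map on $\End E$, since both intertwine the operators $w_1w_2^*$. They therefore differ by an isomorphism of $M$. Finally, the stabilizer fixes every word.
\end{proof}

We call a configuration \emph{irreducible} if $E_i'=E_i$ for all $i$. Put $Q_i=\sum c_ww w^*$, summed over the words of type $i$. The constants $c_w>0$ are chosen so small that the sum converges uniformly, is smooth, and has trace at most $1$. Define
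$$\eps=\prod_i\int_X\det Q_i,\qquad \eps_k=\int_X \tr\Lambda^kQ_1 .$$
These functions are smooth and weakly continuous. The first is positive exactly on the irreducible configurations, and the second exactly when $\operatorname{rank}E_1'\geq k$.

An \emph{elementary} perturbation is a finite sum of terms $\sigma_i=s\otimes w$ and $\varphi_i=\omega\otimes w_1w_2^*+\bar\omega\otimes w_2w_1^*$. Here $s$ is a smooth negative spinor, $\omega$ is a smooth complex self-dual form, and the words have type $i$. At an irreducible configuration these perturbations are dense in the target of the equations. We apply the Sard-Smale theorem to a Banach space of rapidly convergent sums of them, multiplied by $\eps$. This makes the irreducible solutions regular on all levels, and does not change the equations for reducible configurations. We always suppose that such a term has been added last.

All our perturbations take values in the subbundles $E_i'$. A reducible solution of (I$_N$) therefore lives on $E'\oplus E''$, where $E'=E_1'$ and $F^+=\eta$ on $E''$. If $E''$ has rank $n$, then
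\begin{equation}\label{redI}
\eta=c_1(E'')^+/n,\qquad \ch_2(E'')\le c_1(E'')^2/2n .
\end{equation}

Next consider a reducible solution of (II) with both spinors non-zero. Each of the subbundles $E_1'$ and $E_2'\otimes M^{-1}$ is invariant under the endomorphisms of the other, so they are equal or orthogonal. They are not equal, since the complementary line would have $F^+=\zeta\notin\BB$. Hence the bundle is $K\oplus(K'-M)$, where $K=E_1'$ and $K'=E_2'$. The system splits into three parts:
\begin{itemize}
\item the Seiberg-Witten equations for $(K,\psi_1)$, with perturbing form $\zeta$;
\item the Seiberg-Witten equations for $(K',\sqrt2\psi_2)$, with form $\zeta+\eta$;
\item the equation $F^+=\zeta-\eta$ on $K'-2M$.
\end{itemize}
The last gives $\zeta-\eta=(K'-2M)^+$, so $\eta$ and the pair $(K,K')$ determine each other. At such a value of $\eta$, none of $\eta$, $\zeta+\eta$ and $2\zeta-\eta$ lies in $\BB$. A solution with $\psi_2=0$ has $\eta=M^+$, and one with $\psi_1=0$ has $2\zeta-\eta=(c_1(E)-M)^+$. So at this value of $\eta$ neither spinor can vanish, however large the perturbation.

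For both systems, Proposition~\ref{compact} shows that reducible solutions occur at only finitely many values of $\eta$. We call these the \emph{walls}.

\section{Residues at the walls}
Map the solutions of all levels to a countable product of lines, using $\eta$ and the inner products of words. The image $\MM$ is compact and metrizable by Proposition~\ref{compact}, and the image $W$ of the reducible solutions is closed. By that proposition and Lemma~\ref{words}, $\MM^*=\MM\setminus W$ is the disjoint union of the irreducible moduli spaces of the various levels, each with its usual topology. The union of the levels $\geq\ell$ is closed. The positive levels have dimension at most $D-4$, so $\MM^*$ has a fundamental class $[\MM^*]$ in rational Borel-Moore homology.

Fix $x_0\in X$. The connection on $\det E_i$ and the line $\det(E_i)_{x_0}$ define a map $\MM^*\to J\times\CP^\infty$. It is continuous across levels. Indeed, along a weakly convergent sequence of solutions the determinant connections have curvature bounded in $L^6$, so modulo gauge they converge uniformly on all of $X$. The vectors $G(w_1\wedge\dots\wedge w_N)(x_0)$ then give local trivializations of the line.

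Let $\theta\in H^{D-1}(\MM^*;\Q)$ be a polynomial in classes pulled back by these maps. The class $\theta\cap[\MM^*]$ has a boundary in $H_0(W)$. We define $\Res(\eta_0)$ to be the degree of the part of this boundary that lies over $\eta_0$. The boundary vanishes in $H_0(\MM)$, so
\begin{equation}\label{sum}
\sum_{\eta_0}\Res(\eta_0)=0 .
\end{equation}
We first show that classes which are not basic make no contribution, on any level.

\begin{lemma}\label{null}
Suppose that $L$ is not basic. Consider the Seiberg-Witten equations on $L$, with a fixed harmonic perturbing form different from $L^+$. There is an open ball $T$, centred at $0$ in a finite-dimensional space of elementary perturbations, with the following property. If $\PP\to T$ is the parametrized moduli space, then the generator of $H^{\dim T}(T,T\setminus0)$ pulls back to zero in $H_c^{\dim T}(\PP;\Q)$. Any larger ball in a larger space has the same property.
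\end{lemma}

\begin{proof}
Given finitely many words $w_a$, let $O$ be the open set of gauge classes at which they have no common zero on $X$. Every compact set of irreducible classes lies in such a set. Since $u_L=0$, we may suppose that $O$ contains the moduli space, and that the class of the moduli space vanishes in $H_*(O;\Q)$.

Let $\TT$ be the Banach space of perturbations $\sigma=\sum s_a\otimes w_a$, $\varphi=\sum\omega_a|w_a|^2$ with coefficients in $L^6$. At each point of $O$ these fill the target of the equations. So the space $\UU\subset O\times\TT$ of solutions is an affine bundle over $O$, and $\UU\to\TT$ is Fredholm. The fibre over a small smooth regular value $t_0$ is a cycle. It bounds rationally in $O$, and hence it bounds a compact chain in $\UU$.

Choose a finite-dimensional space $\TT_0\ni t_0$ of smooth perturbations such that $\UU\to\TT/\TT_0$ is a submersion along the chain and over the segment $[0,t_0]$. Approximate the image of the chain in $\TT/\TT_0$, relative to its boundary, by a map into a finite-dimensional space $\TT_1/\TT_0$ of smooth perturbations. Lifting through the submersion moves the chain into the regular part of $\PP$, for a large ball $T\subset\TT_1$. On that oriented manifold the pulled back class is Poincar\'e dual to the fibre over $t_0$, so it vanishes. Its extension by zero to $\PP$ vanishes too. The same chain serves for any larger $T$.
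\end{proof}

\begin{proposition}\label{vanish}
Let $L$ and $T$ be as in Lemma~\ref{null}, and add the perturbations $t\in T$ to the system, using words of type $i$. Suppose that, for all $t$, the summand $E_i'$ of every reducible solution over $\eta_0$ is a point of $\PP$. Then $\Res(\eta_0)=0$.
\end{proposition}

\begin{proof}
Form the spaces $\MM_T\supset W_T$ for the family; they are proper over $T$. A generic term multiplied by $|t|^2\eps$ makes the irreducible solutions of the family regular. The family has finitely many walls, so the part $W_0$ of $W_T$ over $\eta_0$ is open and closed. Let $z$ be the component in $W_0$ of the boundary of $\theta\cap[\MM_T^*]$. It is a Borel-Moore class of degree $\dim T$.

Let $e$ be the pull-back of the generator of $H^{\dim T}(T,T\setminus0)$. Cap product with $e$ commutes with the boundary map up to sign. It sends $[\MM_T^*]$ to $[\MM^*]$, because the irreducible solutions at $t=0$ are regular. Hence $\Res(\eta_0)=\pm\langle e,z\rangle$, where $e$ is regarded as a class in $H_c^{\dim T}(W_0)$. By Lemma~\ref{words}, the map $W_0\to T$ factors through a proper continuous map to $\PP$. So this class is zero.
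\end{proof}

When there is no bubbling, a residue is the value of $\theta$ on the link of the reducible solutions, and the usual localization formula computes it (see for instance~\cite{CMS}). Suppose that a compact set $W_0$ of solutions on one bundle has stabilizer a circle, acting with weights $0$ and $\pm1$, and that all other nearby solutions have trivial stabilizer. The weight zero part of the equations gives a class $[W_0]$. The rest of the linearization has an index bundle $\NN$. The value of $\theta$ on the link of $W_0$ is then
\begin{equation}\label{link}
\pm\big\langle\text{coefficient of $y^{-1}$ in }\theta/e(\NN),\ [W_0]\big\rangle .
\end{equation}
Here $y$ is the equivariant parameter, $e$ is the equivariant Euler class, and we expand in descending powers of $y$. To see this, make $W_0$ regular within the fixed set and pass to a Kuranishi model $V_0\to V_1$ over it, with $\NN=V_0-V_1$. The link is dual to $e(V_1)$ in the projective bundle of $V_0$, and integration over the fibre gives \eqref{link}. With our complex orientations the sign does not depend on the Chern classes of the bundles.

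The Euler classes are given by the families index theorem. Take a family of line bundles on $X$ with first Chern class $L+\kappa+x$, where the three terms have degrees $2$, $1$, $0$ along $X$. Put $\omega_L(\kappa)=\frac12\int_XL\kappa^2$ and $\rho(\kappa)=\frac1{24}\int_X\kappa^4$. The index of the Dirac operator has Chern character $e^x(L^2/2+\omega_L(\kappa)+\rho(\kappa))$, and therefore Euler class
\begin{equation}\label{euler}
x^{L^2/2}\exp\big(\omega_L(\kappa)/x-\rho(\kappa)/x^2\big).
\end{equation}
From now on we assume $\det(X)\ne0$, so that $H^*(X;\Q)$ is the exterior algebra on $H^1$. For the universal family over $J$, expanding in a basis of $H^1$ gives
\begin{equation}\label{jac}
\rho=\pm\det(X)\vol_J,\qquad \omega_a\,\omega_b=\pm\det(X)\,(a\cdot b)\vol_J .
\end{equation}
The first formula is the index computation of~\cite{RS}.

\section{Intersections of basic classes}
In this section we apply \eqref{sum} to the system (II), with bundles chosen so that only one wall can contribute.

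\begin{proposition}\label{isotropic}
If $K$ and $K'$ are basic, then $K\cdot K'=0$.
\end{proposition}

\begin{proof}
Given basic classes $K,K'$ and a line bundle $M$, put $E=K\oplus(K'-M)$ and $z=K-K'+M$. Then $4\ch_2(E)=c_1(E)^2+z^2$. So each wall corresponds to a pair $(K+a,K'-a)$ with $(z+2a)^2\geq z^2$. Suppose that
\begin{equation}\label{extreme}
(z+2a)^2<z^2\quad\text{whenever $a\neq0$ and $K+a$, $K'-a$ are basic.}
\end{equation}
Proposition~\ref{vanish} then disposes of every wall with $a\neq0$. By \eqref{sum}, the residue at $a=0$ vanishes for all $\theta$.

The reducible solutions at this wall have level $0$, so \eqref{link} applies. Their class is $u_K\times u_{K'}\times[J]$, where the last factor describes the connection on $M$. The stabilizer acts with weight one on $M$, and trivially on $K$ and $K'$. Write the Chern classes of the three families as $\mathbf K=K+\kappa+x$, $\mathbf K'=K'+\kappa'+x'$ and $\mathbf M=M+\upsilon+y$, and put $\mathbf z=\mathbf K-\mathbf K'+\mathbf M$. Then
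$$\NN=\Ind(\mathbf K'-\mathbf M)+\Ind(\mathbf K+\mathbf M)-\Ind(\mathbf z)-\Ind(-\mathbf z).$$
The determinants of the $E_i$ are $\mathbf K+\mathbf K'\mp\mathbf M$. So $\theta$ may be any product of powers of $y$ and $x+x'$, a class on the Jacobian of $M$, and a class pulled back by the addition map from the Jacobians of $K$ and $K'$.

We first show that all basic classes have square zero. Suppose not. Let $2d>0$ be the largest square, and let $K$ be a vertex of the convex hull of the basic classes with this square. Take $K'=K$ and $M=0$. If $K\pm a$ are basic and $a\ne0$, they do not both have square $2d$, so $a^2<0$. Thus \eqref{extreme} holds.

Write $u_K=\sum_j v_j\times[\CP^{d-j}]$ with $v_j\in H_{2j}(J;\Q)$, and take the least $j$ with $v_j\neq0$. Including the factor $(x+x')^{2(d-j)}$ in $\theta$ replaces $u_K\times u_K$ by a positive multiple of $v_j\times v_j$, and sets $x=x'=0$. The leading term of $1/e(\NN)$ is $\pm y^{-2d}$. If the Pontryagin square of $v_j$ is non-zero, we multiply $\theta$ by $y^{2d-1}$, by a class detecting that square, and by the volume class of the Jacobian of $M$. This gives a non-zero residue.

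Otherwise $j\ge1$, and $v_j$ is a multiple of the class of a subtorus $J'\subset J$ of dimension $2j$. A suitable class pulled back by addition cuts $J'\times J'$ down to a non-zero multiple of the antidiagonal $\kappa'=-\kappa$. There \eqref{euler} gives
$$1/e(\NN)=\pm y^{-2d}\exp\big(2(\rho(\kappa+\upsilon)-\rho(2\kappa+\upsilon))/y^2\big).$$
In the coefficient of $y^{-2d-2}$, the part of degree $2j$ in $\kappa$ is $\pm2(1-4^j)$ times the corresponding part of $\rho(\kappa+\upsilon)$. By \eqref{jac}, its integral over $J'$ is a non-zero multiple of the Poincar\'e dual of $J'$. Multiplying by $y^{2d+1}$ and a complementary class on the Jacobian of $M$, we again obtain a non-zero residue. Both cases are impossible, so every basic class has square zero.

Now let $b$ be the largest product of two basic classes, and suppose that $b>0$. Among the pairs with $K\cdot K'=b$, choose one for which $K+K'$ is a vertex of the convex hull of all such sums. Take $M=-K$, so that $z=-K'$. If $K+a$ and $K'-a$ are basic, then $a^2=2K'\cdot a=-2K\cdot a$. It follows that
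$$(z+2a)^2-z^2=4K'\cdot a=4\big(K'\cdot(K+a)-b\big)\leq0 .$$
If equality holds, the pairs $(K+a,K')$ and $(K,K'-a)$ both have product $b$. Their sums are $K+K'\pm a$, so $a=0$. This proves \eqref{extreme}.

The bundle $\NN$ now has rank $(K+K')^2/2=b$. For $\theta=y^{b-1}\vol_J$, with the volume class taken on the Jacobian of $M$, the residue is $\pm\SW(K)\SW(K')\neq0$. This contradiction shows that $b\le0$. The proposition follows because the set of basic classes is symmetric.
\end{proof}

\section{Counting flat connections}
By Proposition~\ref{isotropic}, we may fix an isotropic summand $P$ of rank $3$ that contains the basic classes. Theorem~\ref{flat} will be proved by induction on $N$. The induction passes through classes of $P$ which are not primitive, so we first extend the definition of $q$ to these.

A \emph{flag} in a bundle $E$ of rank $n$ is an ordered splitting of $E_{x_0}$ into orthogonal lines. Let $\pi_1,\dots,\pi_n$ be the projections, extended over a ball about $x_0$ by radial parallel transport. Let $\lambda_1,\dots,\lambda_n$ be small self-dual forms supported in the ball. To \emph{flag} a system of equations, we add a flag to the unknowns and add $\sum\lambda_j\pi_j$ to the right side of the curvature equation. We also cap with the Euler class of the tangent bundle of the flag manifold, by adjoining the zero section of that bundle as a further equation. Where stabilizers are trivial and $\lambda=0$, this multiplies counts by $n!$.

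For a non-empty set $I$ of indices, let $\lambda_I\in\HH$ be the average of the harmonic projections of the $\lambda_j$ with $j\in I$. We call $\lambda$ \emph{generic} if $\lambda_I-\lambda_{I'}\notin\BB$ whenever $I\neq I'$. This excludes countably many affine subspaces of codimension three.

Given $c\in P$, take the bundle of rank $n$ with $c_1=c$ and $\ch_2=0$. Consider the trace-free part of the flagged equation $F_A^+=0$, with fixed determinant, modulo gauge transformations of determinant one. For small $\lambda$ the moduli space is compact, because the energy is too small for a bubble. For generic $\lambda$ the stabilizers are central, as one sees by taking traces on the summands of a splitting. Any two small generic $\lambda$ are joined by a path of such, so the count does not depend on $\lambda$. We denote it by $n!\,q(n,c)$. Note that $q(1,c)=1$. If $c$ is primitive, no projectively flat connection splits, so we may let $\lambda$ go to $0$ and recover the earlier definition.

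\begin{proposition}\label{recursion}
For $N\geq2$ and $c\in P$,
$$\frac{q(N,c)}{N^2}=\pm\sum_{L\in P}\SW(L)\,\frac{q(N-1,c-L)}{(N-1)^2},$$
where the sign depends only on $N$.
\end{proposition}

\begin{proof}
We use (I$_N$) with $c_1(E)=c$ and $\ch_2(E)=0$. Then $D=3$, and we take $\theta=c_1(\det E_{x_0})$. Let
$$\GG=\{a^+/n : a\in P,\ 1\le n\le N\}.$$
This is a closed discrete subset of $\HH$, since the self-dual and anti-self-dual parts of an isotropic class have equal norm.

Start with a generic sum of elementary perturbations, multiplied by $\eps_2$. It leaves the equations of rank one unchanged, and makes the irreducible solutions of (I$_k$) regular for all $k\geq2$ and all bundles. It has the following property.
\begin{itemize}
\item[$(*)$] On a bundle of rank $k\le N$ with $c_1\in P$ and $\ch_2>0$, every solution of (I$_k$) is reducible and has $\eta\in\BB\setminus\GG$.
\end{itemize}
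For otherwise either $E''=0$, or $c_1(E'')\in P$ and $\ch_2(E'')\leq0$ by \eqref{redI}. In both cases $c_1(E')\in P$ and $\ch_2(E')>0$, so $E'$ has some rank $k'\geq2$. But then the formal dimension $3-(4k'-2)\ch_2(E')$ is negative.

\smallskip
\emph{Walls outside $\GG$.} At such a wall $E'\neq0$. If $E'$ is a line bundle $L$, then $L$ is determined by $\eta$, and we have $L\notin P$ and $\eta\ne L^+$. In particular $L$ is not basic. Choose one ball $T$ that satisfies Lemma~\ref{null} for the finitely many $L$ that occur. We will modify the perturbation so that, for all $t\in\overline T$, there are no solutions with $\eta\notin\GG$ and $2\le\operatorname{rank}E'\le N-1$. We remove the ranks $k=2,\dots,N-1$ in turn, by adding a term that is scalar on $E'$ when $E'$ has rank $k$.

We need a formula for the projection onto $E'$. Let $\gamma>0$ be a lower bound for the scalar Green's function of $1+\Delta$. If $E'$ has rank $k$, then $Q_1\geq\tr\Lambda^kQ_1$ on $E'$, since the eigenvalues of $Q_1$ are at most $1$. Hence $GQ_1\geq\gamma\eps_k$ on $E'$. Choose a smooth bounded function $\chi$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$. Then
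$$\Pi_k=\chi\big(GQ_1/\gamma\eps_k\big)$$
is bounded, smooth and weakly continuous where $\eps_k>0$. It equals the projection onto $E'$ when $E'$ has rank $k$.

Let $h\in\HH$ be the harmonic projection of $\tr(\mu(\psi_1)+\varphi_1)$, where $\varphi_1$ is the perturbation constructed so far. Let $\eta_0\notin\GG$ be one of the finitely many walls at which rank $k$ occurs for some $t\in\overline T$. By \eqref{redI}, the summands $E'$ of rank $k$ at this wall have a fixed first Chern class $c'$, and their $\ch_2$ has a topological lower bound.

Consider all solutions of (I$_k$) with these Chern classes and $t\in\overline T$. Here the perturbation is evaluated at $\eta_0$, and we call the unknown harmonic form $\eta'$. These solutions satisfy $h=(c')^+-k\eta'$, and on the reducible ones $\eta'$ takes finitely many values. By Proposition~\ref{compact}, the values of $(h,\eps_k)$, for all the walls $\eta_0$ together, form a compact set $C\subset\HH\times[0,\infty)$. It meets $\HH\times0$ in a finite set $F\times 0$.

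Choose $o\in\HH\setminus\BB$ so that the segments $(f,o]$, $f\in F$, miss $\BB$. Choose bump functions $\beta_f\colon\HH\to[0,1]$ with disjoint supports and $\beta_f(f)=1$, and put
$$\Phi(h,s)=o+e^{-s}\sum_{f\in F}\beta_f(h)(f-o).$$
Then $\Phi(f,0)=f$, while $\Phi(h,s)\notin\BB$ for $s>0$. Multiply $(\Phi(h,s)-h)/k$ by a smooth cut-off function on $\{s>0\}$, equal to $1$ on $C$ and supported within distance $\min(s,1)$ of $C$. The result $\xi(h,s)$ is bounded, and extends continuously by zero to $s=0$. We add to $\varphi_1$ the admissible term
$$b(\eta)\,\xi(h,\eps_k)\,\Pi_k .$$
Here $b\colon\HH\to[0,1]$ is smooth, equals $1$ at the walls $\eta_0$ under consideration, and vanishes near $\GG$. We also make it vanish at all the other points that can be walls for a perturbation of the new size. There are finitely many of these, by \eqref{redI} and the curvature bound.

Suppose that the new equations had a solution over $\eta_0$ with $E'$ of rank $k$. Its summand $E'$ would solve the old equations with $\eta'=\eta_0+\xi$, so $(h,\eps_k)\in C$. Taking the trace would give
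$$\Phi(h,\eps_k)=h+k\xi=(c')^+-k\eta_0\in\BB,$$
which is false. By the choice of $b$, rank $k$ occurs at no other wall outside $\GG$. The new term vanishes when $E'$ has smaller rank, and it is smooth on irreducible configurations. This completes the inductive step.

After the last step, we restore regularity by a term multiplied by $\eps$. Proposition~\ref{vanish} now shows that $\Res(\eta_0)=0$ for all $\eta_0\notin\GG$.

\smallskip
\emph{Walls in $\GG$.} Let $\Omega$ be a small closed ball about $\eta_0\in\GG$, on which the functions $b$ vanish. By $(*)$ and regularity, all solutions over $\Omega$ have level $0$. So, up to a fixed sign, $\Res(\eta_0)$ is the value of $\theta$ on the moduli space over $\partial\Omega$.

Flag the equations with a small generic $\lambda$. There is still no bubbling over $\Omega$, and stabilizers over $\partial\Omega$ are still trivial. Otherwise, letting $\lambda\to0$ in Proposition~\ref{compact} would give a solution of positive level over $\Omega$, or a reducible solution over $\partial\Omega$. Hence $N!\Res(\eta_0)$ is the total value of $\theta$ on the links of the flagged solutions over $\Omega$ with non-trivial stabilizer.

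Let $E''$ be an eigenbundle of a stabilizing gauge transformation, with eigenvalue different from $1$. It is parallel and orthogonal to all words. Its fibre at $x_0$ is spanned by the lines with indices in some set $I$, of size $n$ say, and
$$\eta+\lambda_I=c_1(E'')^+/n .$$
As $\lambda$ is generic, $\eta$ determines $I$. So the stabilizer is the circle of scalars on $E''$. We now write $E'$ for the orthogonal complement of $E''$, and $k=N-n$ for its rank. When $\Omega$ and $\lambda$ are small, the curvature bound forces $c_1(E'')^+/n=\eta_0$, so both summands have $c_1\in P$. Moreover $\ch_2(E'')\le0$ by the Chern-Weil formula, and $\ch_2(E')\leq0$ by $(*)$ and compactness. Hence both are zero.

For given $I$, the fixed set is the product of the flagged moduli spaces of $E'$ and $E''$. The trace of the equation on $E''$ fixes $\eta$, and confines the determinant connection to a copy of $J$. Tensoring with flat line bundles covers the problem for $E''$, with degree $n^4$, by the product of $J$ and the problem with fixed determinant. So its class is $n!\,q(n,c_1(E''))/n^4$ times the class of an orbit of $J$.

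The problem for $E'$, at this value of $\eta$, has dimension zero and trivial stabilizers. Its count is $1$ if $k=0$, and $\SW(c_1(E'))$ if $k=1$. If $k\geq2$ the count is zero, as we see by varying $\eta$. By $(*)$ and Proposition~\ref{compact}, for small $\lambda$ bubbling is confined to small balls about finitely many points of $\BB\setminus\GG$. Non-trivial stabilizers occur for only countably many $\eta$, and there are no solutions for large $\eta$. Since $\dim\HH=3$, we can move $\eta$ to infinity along a path that avoids both the balls and the countable set.

It remains to evaluate \eqref{link}. The normal directions in the flag manifold cancel against the adjoined equation, leaving
$$\NN=\Ind(E'')-\Ind\big((E')^*\otimes E''\big)-\Ind\big(E'\otimes (E'')^*\big).$$
Along an orbit of $J$, each term has rank zero, and has $\ch_1=\omega_a$ for some $a\in P$. By \eqref{jac}, all products of these classes vanish. Also $\ch_2(\NN)=n(1-2k)\rho$ and $\theta=ny$. So the coefficient of $y^{-1}$ in $\theta/e(\NN)$ is $n^2(1-2k)\rho$.

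There is one set $I$ with $k=0$, and there are $N$ sets with $k=1$. After division by $N!$, the resulting contributions to the residues are
$$\pm\det(X)\frac{q(N,c)}{N^2}\qquad\text{and}\qquad\pm\det(X)\SW(L)\frac{q(N-1,c-L)}{(N-1)^2},$$
at $\eta_0=c^+/N$ and at $\eta_0=(c-L)^+/(N-1)$ respectively. The signs depend only on $k$ and $N$. The proposition follows from \eqref{sum} on dividing by $\det(X)$.
\end{proof}

Since $q(1,c)=1$ and $\sum_{L\in P}\SW(L)=\m(X)$, induction gives $q(N,c)=\pm N^2\m(X)^{N-1}$ for all $c\in P$, with a sign depending only on $N$. This proves Theorem~\ref{flat}.

\section{Completion of the argument}
For the prime $2$, Theorem~\ref{main} is the result of~\cite{RS}. Fix an odd prime $p$ and a primitive class $c\in P$. Put $\Gamma=H^1(X;\Z/p)$, and let $\phi\colon\Lambda^2\Gamma\to H^2(X;\Z/p)$ be the cup product. Let $\nu$ be the number of $\beta\in\Lambda^2\Gamma$ such that
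$$\beta\wedge\beta=0,\qquad \phi(\beta)=c \bmod p .$$

\begin{proposition}\label{modp}
$q(p,c)\equiv p^2\nu\pmod{p^3}$.
\end{proposition}

\begin{proof}
The group $\Gamma$ has order $p^4$. It acts on gauge classes of connections with fixed determinant, by tensoring with flat line bundles, and the action preserves the equations and the orientation. All the solutions have irreducible holonomy. A line bundle in $\Gamma$ fixes such a connection exactly when it is a parallel summand of $\End E$, and by Schur's lemma it occurs there at most once. So the stabilizer $H\subset\Gamma$ has order at most $p^2$. Equality holds exactly when the holonomy in $\PU(p)$ is conjugate to the group $(\Z/p)^2$ generated by the clock and shift matrices.

A flat connection with this holonomy is given by two independent classes $a,b\in\Gamma$. The normalizer of $(\Z/p)^2$ acts on them through $SL_2(\Z/p)$. These connections therefore correspond to the non-zero decomposable elements $a\wedge b$ of $\Lambda^2\Gamma$. With the generators suitably ordered, the obstruction to lifting to $SU(p)$ is $a\cup b$. The flat bundle is isomorphic to the projectivization of $E$ exactly when this class is $c$ modulo $p$. Hence there are $\nu$ orbits of size $p^2$.

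At any solution, the kernel and cokernel of the deformation operator are isomorphic representations of $H$. Indeed, each isotypic part of the operator is $d^*+d^+$ coupled to a flat bundle, and so has index zero. We can therefore achieve transversality equivariantly, in a finite-dimensional reduction. Starting with the largest stabilizers, we make the section transverse along each fixed set, and then change its normal derivative to an isomorphism at each of the finitely many zeros.

The orbits of size $p^2$ consist of isolated fixed points, so they remain solutions. At such a point $H$ has odd order and no invariant vectors. It follows that any two invertible equivariant compact perturbations of the deformation operator are homotopic through such perturbations. One of them can be chosen complex linear, so the point has sign $+1$. Every other orbit has size divisible by $p^3$.
\end{proof}

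Combining Proposition~\ref{modp} with Theorem~\ref{flat}, we obtain
$$\m(X)^{p-1}\equiv\pm\nu\pmod p .$$
To compute $\nu$, we use the identity $\phi(\beta)\cdot\phi(\beta')=\pm\det(X)\,\beta\wedge\beta'$.

Suppose that $p$ does not divide $\det(X)$. Then $\phi$ is an isomorphism. The unique $\beta$ with $\phi(\beta)=c$ satisfies $\beta\wedge\beta=0$, because $c^2=0$. Thus $\nu=1$, and $p$ does not divide $\m(X)$.

Suppose that $p$ divides $\det(X)$. Then the image of $\phi$ is isotropic, so it has dimension at most three. Hence $\phi^{-1}(c)$ is either empty or an affine space of dimension at least three. By the Chevalley-Warning theorem, the number of zeros of the quadratic polynomial $\beta\wedge\beta$ on it is divisible by $p$. Thus $p$ divides $\m(X)$, and Theorem~\ref{main} is proved.

\section{Examples}
The individual invariants obey no analogue of Theorem~\ref{main}. Knot surgery~\cite{FS} on $T^4$ gives homology tori of determinant $1$ whose invariants are the coefficients of an arbitrary Alexander polynomial $\Delta$. The invariant of the spin structure can therefore be any odd integer. The sum of the invariants is $\Delta(1)=\pm1$, as the theorem requires.

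Nor is $|\m(X)|$ a function of $\det(X)$. For $X=S^1\times Y$, the theorem of Meng and Taubes gives $\m(X)=\pm\det(X)^2$, and every determinant occurs; see \cite[\S5]{RS}. For comparison, let $n$ be odd. Perform logarithmic transformations of multiplicity $n$ on three fibres of $T^2\times T^2\to T^2$, in the directions $(1,0)$, $(0,1)$ and $(-1,-1)$. The result is a K\"ahler elliptic surface with $H_1\cong\Z^4$ and determinant $n^2$. It is spin because its determinant is odd. By~\cite{FM}, its Seiberg-Witten polynomial is a unit times $\prod_{i=1}^3(1+t_i+\dots+t_i^{n-1})$, where the $t_i$ are the multiple fibres. So $\m(X)=\pm n^3$, while a product with the same determinant has $\m(X)=\pm n^4$.

If $X$ contains a non-separating $3$-torus, Lin and Miller Eismeier~\cite{LME} show that
$$\m(X)=\pm\det(X)\cdot\big|\operatorname{coker}\big(H^2(X)\to H^2(T^3)\big)\big| .$$
This agrees with Theorem~\ref{main}. If $p$ does not divide $\det(X)$, then restriction to $T^3$ is onto in mod $p$ cohomology, so $p$ does not divide the second factor.

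\begin{remark}
The statement of Theorem~\ref{main} makes sense when $\det(X)=0$, and would then say that $\m(X)=0$. This holds for products, by the formula above. Our argument does not reach this case: the relation in Proposition~\ref{recursion} arises multiplied by $\det(X)$, and the proof of Proposition~\ref{isotropic} also uses $\det(X)\neq0$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Baraglia} D. Baraglia, \emph{The mod 2 Seiberg-Witten invariants of spin structures and spin families}, arXiv:2303.06883.
\bibitem{Bauer} S. Bauer, \emph{Almost complex 4-manifolds with vanishing first Chern class}, J. Differential Geom. \textbf{79} (2008).
\bibitem{CMS} K. Cieliebak, I. Mundet i Riera and D. Salamon, \emph{Equivariant moduli problems, branched manifolds, and the Euler class}, Topology \textbf{42} (2003).
\bibitem{FL} P. Feehan and T. Leness, \emph{PU(2) monopoles and relations between four-manifold invariants}, arXiv:dg-ga/9709022.
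\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998).
\bibitem{FM} R. Friedman and J. Morgan, \emph{Obstruction bundles, semiregularity, and Seiberg-Witten invariants}, Comm. Anal. Geom. \textbf{7} (1999).
\bibitem{HLW} He, Li and Wang, \emph{The Seiberg-Witten simple type conjecture}, arXiv:2612.19395.
\bibitem{Joyce} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.
\bibitem{Kronheimer} P. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005).
\bibitem{Li} T.-J. Li, \emph{Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006).
\bibitem{LME} F. Lin and M. Miller Eismeier, \emph{On integral rigidity in Seiberg-Witten theory}, arXiv:2409.17884.
\bibitem{MM} M. Mari\~no and G. Moore, \emph{The Donaldson-Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. \textbf{199} (1998).
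\bibitem{Mochizuki} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem{MS} J. Morgan and Z. Szab\'o, \emph{Homotopy K3 surfaces and mod 2 Seiberg-Witten invariants}, Math. Res. Lett. \textbf{4} (1997).
\bibitem{PT} V. Pidstrigach and A. Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg-Witten classes}, arXiv:dg-ga/9507004.
\bibitem{RSa} D. Ruberman and N. Saveliev, \emph{Rohlin's invariant and gauge theory III. Homology 4-tori}, Geom. Topol. \textbf{9} (2005).
\bibitem{RS} D. Ruberman and S. Strle, \emph{Mod 2 Seiberg-Witten invariants of homology tori}, Math. Res. Lett. \textbf{7} (2000).
\bibitem{Zentner} R. Zentner, \emph{PU(N) monopoles, higher rank instantons, and the monopole invariants}, arXiv:0803.0025.
\end{thebibliography}

\end{document}
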